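\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}

\title{Faster Approximate and Exact Euclidean Transportation\\ in Every Fixed Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of the Euclidean transportation problem consists of $n$ points in $\R^d$, for a constant $d\ge2$. They are divided into a red set $R$ with integer supplies and a blue set $B$ with integer demands, all at most $U$. The task is to move the supply to the demand with the least total distance. We give three algorithms.
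\begin{itemize}
\item For every input of spread $\Phi$, a $(1+\eps)$-approximation in $n\,\eps^{-(d-1)/4-o(1)}\polylog(nU\Phi)$ expected time. The exponent of $1/\eps$ is half of what any Steiner spanner allows.
\item If $B$ has a regularity property that almost every sample from a bounded density on the unit cube has, then for \emph{all} red sets with polynomially bounded coordinates and all supplies, a solution with error $n^{-O(1)}$ per unit of supply in $n^{1+o(1)}\polylog U$ expected time.
\item An exact algorithm. Its expected time is $n^{1+o(1)}\polylog U$ when $B$ is such a sample and $R$ is an arbitrary fixed set with polynomially bounded coordinates and inverse-polynomial separation.
\end{itemize}
\end{abstract}

\section{Introduction}

Let $R,B\subset\R^d$ contain $n$ distinct points in total, where $d\ge 2$ is a constant. Each point $p$ has an integer $\lambda(p)\in[1,U]$, and both colors have the same total $\Lambda=\lambda(R)=\lambda(B)$. A \emph{transportation map} is a nonnegative integer matrix $\tau$, indexed by $R\times B$, whose row and column sums are given by $\lambda$. Its cost is $\mu(\tau)=\sum_{r,b}\tau(r,b)\|r-b\|$, where $\|\cdot\|$ is the Euclidean norm. We look for a cheapest map $\tau^*$, whose cost is the \emph{earth mover's distance}. Unit supplies give Euclidean bipartite matching. The \emph{spread} $\Phi$ is the diameter of $R\cup B$ divided by its smallest interpoint distance.

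Agarwal, Fox, Panigrahi, Varadarajan, and Xiao~\cite{AFPVX} gave a $(1+\eps)$-approximation that takes $n^{3/2}\eps^{-d}\polylog(nU)$ time. They also gave an exact $n^2\polylog n$ time algorithm for the plane. Later approximation schemes are near-linear in $n$~\cite{KNP,FL20}, and that of Fox and Lu~\cite{FL23} takes $n\eps^{-(d+2)}\polylog n$ time. One can also run a fast flow algorithm~\cite{CKL,Wice} on a Steiner spanner with about $n\eps^{-(d-1)/2}$ edges~\cite{LS}. This approach goes no further, since some point sets have no sparser Steiner spanner~\cite{BT}.

Much less is known about exact solutions. Sharathkumar~\cite{Sha} solved planar matching with polynomially bounded integer coordinates in roughly $n^{3/2}$ time. Gattani, Raghvendra, and Shirzadian~\cite{GRS} considered matching two samples from one unknown distribution, with no assumption on its density. Their expected time is $\tilde O(n^{7/4}\log\Phi)$ in the plane. In $\R^d$ it is that of $\tilde O(n^{2-1/(2d)}\log\Phi)$ weighted nearest-neighbor operations. Multiscale methods~\cite{OR,Sch} are fast in experiments, but we know of no near-linear bound for them.

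\paragraph{Our results.}
The first result (Section~\ref{sec:approx}) holds for all inputs. It is a $(1+\eps)$-approximation with expected running time
\[
 n\,\eps^{-(d-1)/4}\,2^{O(\sqrt{\log(1/\eps)})}\polylog(nU\Phi).
\]
For comparison, Arya, da Fonseca, and Mount~\cite{AFM} need about $n\eps^{-d/4}$ time to approximate a single closest red--blue pair.

The other two results concern \emph{$\phi$-smooth} blue sets, where $1\le\phi\le n$. This means that the blue points are independent random points of $[0,1)^d$ whose densities sum to at most $\phi n$ everywhere. Examples are samples from a density bounded by $\phi$, jittered grids with $\phi=O(1)$, and adversarial points perturbed uniformly in cubes of side $\phi^{-1/d}$, as in smoothed analysis~\cite{ST}. The red points are never perturbed.

The second result (Section~\ref{sec:accurate}) says that, with high probability, such a set $B$ is easy against every opponent. Even if $R$ and $\lambda$ are chosen after $B$ is seen, inverse-polynomial additive error takes $\phi n^{1+o(1)}\polylog U$ time. The third result (Section~\ref{sec:exact}) is an algorithm that is always exact. It has the same expected running time when $R$ is polynomially separated and both $R$ and $\lambda$ are fixed in advance. We do not improve the worst-case time for exact solutions, and our bounds are not strongly polynomial.

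All three algorithms approximate dual slacks instead of distances. A constant-factor approximation of the slacks shrinks the duality gap by a constant factor (Section~\ref{sec:flows}). The main work is to show that the slacks between arbitrary weighted sites and a regular point set have such an approximation of almost-linear size, and to construct it (Section~\ref{sec:slack}). The region where a site is nearly tight is far from convex. We lift it to the surface of a cone inside a convex cap, and charge its area to a weighted volume of the cap. The first result follows by routing through a regular set of Steiner points.

Several ingredients have precedents. Iterating an approximate solver on a residual problem appears in~\cite{KS,Zuz}, and compressing bicliques in geometric flow problems in~\cite{CCCK}. The lifting is Aurenhammer's~\cite{Aur}. Packing caps by disjoint central regions is the idea behind Macbeath regions and economic cap coverings~\cite{BL,AFM}. Steiner points at spacing $\sqrt\eps$ are used in~\cite{LS}, and treating small well-separated pairs by brute force is standard for closest pairs (see~\cite{AFM}). Our isolation argument is in the spirit of~\cite{BV}.

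We work on a real RAM with square roots. Hidden constants depend on $d$.

\section{A Reduction to Sparse Flows}\label{sec:flows}

Let $c:R\times B\to[0,M]$ be any cost function, with optimal cost $\OPT$. A function $y:R\cup B\to\R$ is \emph{feasible} if every \emph{slack}
\[
 s(r,b)=c(r,b)-y(r)-y(b)
\]
is nonnegative. Put $\val(y)=\sum_p\lambda(p)y(p)$ and $\gap(y)=\OPT-\val(y)$. Write $c(\tau)$ and $s(\tau)$ for the total cost and total slack of a map. Then $c(\tau)=\val(y)+s(\tau)$, so $0\le\gap(y)\le s(\tau)$.

A feasible $y$ is \emph{normalized} if $y(R)\subseteq[-M,0]$ and $y(B)\subseteq[0,M]$. Its slacks are then at most $2M$. To normalize a feasible $y$, shift the two colors in opposite directions until $\max_R y=0$, which forces $\max_B y\le M$. Then raise red values below $-M$ to $-M$, and raise negative blue values to $0$. This keeps $y$ feasible and does not decrease $\val(y)$.

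A \emph{slack graph} for $y$, with \emph{stretch} $\alpha$ and \emph{error} $e(r,b)$, is a directed acyclic graph $H$ with nonnegative lengths. No arc enters $R$ or leaves $B$, every path has at most five arcs, and
\[
 d_H(r,b)\le s(r,b)\le\alpha\bigl(d_H(r,b)+e(r,b)\bigr)\qquad\text{for all }(r,b)\in R\times B .
\]

We use the following theorem of Wice~\cite[Theorem 2.1]{Wice}. In a graph of size $m$ whose integer capacities, costs, and demands have magnitude at most $K$, an integral minimum-cost flow and optimal vertex prices can be found in $m\polylog(m+K)$ expected time. One may instead use~\cite{CKL} and obtain the prices from~\cite{BNW}. This costs an extra factor $n^{o(1)}$ in our theorems.

\begin{lemma}\label{lem:iterate}
Let $\alpha\ge1$ be a constant, $0<\eta\le M$, and $0\le\eps\le1/(2\alpha)$. Suppose that for every normalized feasible $y$ we can build, in time $T\ge n$, a slack graph with stretch $\alpha$ and error $\eta+\eps c(r,b)$. Then in $T\polylog(TUM/\eta)$ expected time we can find a map $\tau$ and a normalized feasible $y$ with $s(\tau)=O(\eta\Lambda+\eps\OPT)$.
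\end{lemma}

\begin{proof}
Start with $y=0$, and repeat the following round. Build $H$, truncate its lengths at $2M$, and round them down to multiples of $\eta$. The result is a slack graph with error $6\eta+\eps c(r,b)$. Give every arc capacity $\Lambda+1$ and compute a minimum-cost flow, of cost $v$, that meets the supplies and demands. Since paths have at most five arcs, the flow decomposes in linear time into a map $\tau$.

Let $\chi=6\eta\Lambda+\eps\OPT$. We have $s(\tau)\le\alpha(v+6\eta\Lambda+\eps c(\tau))$ and $c(\tau)\le\OPT+s(\tau)$. Hence
\begin{equation}\label{eq:round}
 \gap(y)\le s(\tau)\le2\alpha(v+\chi).
\end{equation}
No arc is saturated. The prices therefore give a function $\pi$ on $R\cup B$ with $\val(\pi)=v$ and $\pi(r)+\pi(b)\le d_H(r,b)\le s(r,b)$. So $y+\pi$ is feasible and has gap $\gap(y)-v$. Thus $v\le\gap(y)$, and by~\eqref{eq:round} the new gap is at most $(1-\frac1{2\alpha})\gap(y)+\chi$. Normalize $y+\pi$ and continue.

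The initial gap is at most $M\Lambda$, so after $O(\log(2M/\eta))$ rounds it is $O(\chi)$. In the next round, \eqref{eq:round} and $v\le\gap(y)$ give $s(\tau)=O(\chi)$. Return this $\tau$ and the $y$ from which it was computed.
\end{proof}

\section{Compressing the Slacks}\label{sec:slack}

\subsection{A high-level description}

Fix $\theta=1/1000$. A \emph{patch} consists of a finite set $A\subset\R^d$ of \emph{sites} with weights $y(a)$, a closed box $Q$ of some dimension $k\ge1$, and a finite set $X\subset Q$. We require, for some $L>0$, that
\[
 L\le\|x-a\|\le(1+\theta)L\qquad\text{for all }a\in A,\ x\in Q .
\]
Define
\[
 f_a(x)=\|x-a\|-y(a),\qquad \psi_A(x)=\min_{a\in A}f_a(x),\qquad s_A(a,x)=f_a(x)-\psi_A(x).
\]

A \emph{conic range} is an intersection of at most $2d+4$ sets of the form $\{x:\langle u,x\rangle+v\|x-a\|\le w\}$, with $u,a\in\R^d$ and $v,w\in\R$. A finite subset $X$ of a $k$-flat $\Pi$ is \emph{$(\kappa,\Gamma)$-regular}, where $\kappa\ge1$, if
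\[
 |X\cap W|\le\kappa+\Gamma\vol_k(W\cap\Pi)\qquad\text{for every conic range }W .
\]
Subsets of $X$ inherit this property. For a patch, $\Pi$ is the flat spanned by $Q$.

Given a slack function on $A\times X$, a \emph{$(\delta,\delta')$-cover} is a family of pairs $(A_i,X_i)$ with two properties. Every pair of slack at most $\delta$ lies in some $A_i\times X_i$, and every pair in any $A_i\times X_i$ has slack at most $\delta'$. The \emph{size} of the cover is $\sum_i(|A_i|+|X_i|)$.

\begin{lemma}\label{lem:patch}
Consider a patch in which $X$ is $(\kappa,\Gamma)$-regular and the weights lie in an interval of length $M\ge L$. Given $0<\eta\le M$, we can compute the following in time
\[
 O\Bigl(\bigl(\kappa|A|+|X|+\Gamma\vol_kQ\bigr)\,2^{O(\sqrt{\log(2+L/\eta)})}\log(2M/\eta)\Bigr).
\]
\begin{enumerate}
\item Numbers $t_A(x)$ with $|t_A(x)-\psi_A(x)|\le5\eta$ for all $x\in X$.
\item A graph $H_A$, with arcs from $A$ to auxiliary \emph{hubs} and from hubs to $X$, such that
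\[
 d_{H_A}(a,x)\le s_A(a,x)\le28\,d_{H_A}(a,x)+14\eta .
\]
Each hub has one length, shared by all paths through it, which is $0$ or at least $\eta$. The hubs of length $0$ form an $(\eta,14\eta)$-cover.
\end{enumerate}
The algorithm does not use $\kappa$ or $\Gamma$.
\end{lemma}

It suffices to compute $t_A$ and a $(\delta,14\delta)$-cover for each $\delta=\eta,2\eta,4\eta,\dots$, up to the first value exceeding $2M$. Each member $(A_i,X_i)$ becomes a hub joined to $A_i$ and $X_i$. Its length is $0$ if $\delta=\eta$ and $\delta/2$ otherwise. Since $s_A\le2M$, this graph has the stated properties.

We first construct covers for affine functions and bound their size. We then apply that construction to a lifting of the patch.

\subsection{Covers for affine functions}\label{sec:affine}

Let $Z\subset\R^D$ be finite, with $D$ constant, and let each $a\in A$ have an affine function $\ell_a$. Put $\Psi=\min_a\ell_a$ and $S(a,z)=\ell_a(z)-\Psi(z)$. The function $S(a,\cdot)$ is convex and nonnegative on $\R^D$. Fix $\beta\ge2$ and scales $\gamma_j=\gamma_0\beta^{-j}$, where $\gamma_0$ bounds $S$ on $A\times Z$.

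For each $j$ we build a $(\gamma_j,4\gamma_j)$-cover $\cC_j$ for $S$ whose sets of sites are disjoint. We start from $\cC_0=\{(A,Z)\}$ and obtain $\cC_j$ from $\cC_{j-1}$ in three steps.

\begin{enumerate}
\item For each $(A',Z')\in\cC_{j-1}$, choose \emph{pivots} $z_0,z_1,\dots\in Z'$. The first is arbitrary. Each later one is a point farthest from the flat spanned by its predecessors, and we stop when this flat contains $Z'$. Partition $A'$ into \emph{classes} according to the vector $\bigl(\lfloor 2^{D+1}\ell_a(z_i)/\gamma_j\rfloor\bigr)_i$, and pick a representative from each class.
\item For $z\in Z$, let $\Psi_j(z)$ be the least value $\ell_{\bar a}(z)$ over all representatives $\bar a$ that come from members $(A',Z')$ with $z\in Z'$.
\item For each class $A''$ of $(A',Z')$, with representative $\bar a$, let $Z''=\{z\in Z':\ell_{\bar a}(z)\le\Psi_j(z)+2\gamma_j\}$. Add $(A'',Z'')$ to $\cC_j$ if $Z''\ne\emptyset$.
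\end{enumerate}

\begin{lemma}\label{lem:affine}
$\cC_j$ is a $(\gamma_j,4\gamma_j)$-cover, and $\Psi\le\Psi_j\le\Psi+\gamma_j$ on $Z$. The three steps take time $\beta^{O(1)}$ times the size of $\cC_{j-1}$.
\end{lemma}

\begin{proof}
For $z\in Z'$, write $z-z_0=\sum_{i\ge1}x_i(z_i-z_0)$. Project this equation on the $i$th Gram--Schmidt direction. Since $z_i$ was a farthest point, we get $|x_i|\le1+\sum_{l>i}|x_l|$. So $z$ is an affine combination of the pivots whose coefficients have total magnitude at most $2^{D+1}$. Hence two functions of one class differ by at most $\gamma_j$ on $Z'$.

A site attaining $\Psi(z)$ lies with $z$ in a member of $\cC_{j-1}$, which gives the bound on $\Psi_j$. Suppose $S(a,z)\le\gamma_j$. Then $(a,z)$ lies in a member of $\cC_{j-1}$, and the representative of $a$ has $\ell_{\bar a}(z)\le\Psi(z)+2\gamma_j$. So the pair is kept. Conversely, a kept pair has $\ell_a(z)\le\Psi_j(z)+3\gamma_j\le\Psi(z)+4\gamma_j$.

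At each pivot, the functions of $A'$ take values in an interval of length $4\gamma_{j-1}=4\beta\gamma_j$. Each member therefore has $O(\beta)^{D+1}$ classes, which gives the time bound.
\end{proof}

\subsection{Size analysis}\label{sec:size}

Fix a level $j\ge1$ and write $\gamma=\gamma_j$. A site is \emph{live} if it occurs in $\cC_j$. Let $N_a$ be the number of $z\in Z$ with $S(a,z)\le4\gamma$.

Suppose we have a convex body $\Omega\supseteq Z$ and continuous convex functions $\sigma_a$ on $\Omega$ such that
\begin{equation}\label{eq:sigma}
 \sigma_a\ge S(a,\cdot)\ \text{ on }\Omega,\qquad \sigma_a(z)\le5\max\{S(a,z),\gamma\}\ \text{ for }z\in Z .
\end{equation}
The \emph{cap} of a live site $a$ is $K_a=\{z\in\Omega:\sigma_a(z)\le40\gamma\}$. There is a point $z_a\in Z$ with $S(a,z_a)\le4\gamma$. It has $\sigma_a(z_a)\le20\gamma$, so $K_a$ has nonempty interior.

Let $T_a$ be a simplex of maximum volume in $K_a$. By maximality, the barycentric coordinates of every point of $K_a$ with respect to $T_a$ lie in $[-1,1]$. Let $E_a\supseteq K_a$ be the simplex where all these coordinates are at least $-1$. Let the \emph{core} $T_a^\circ\subset K_a$ be the simplex where all are at least $1/(2D+2)$. Then $\vol E_a=O(\vol T_a^\circ)$. These objects are used only in the analysis.

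\begin{lemma}\label{lem:size}
There is a set $A^*$ of live sites with pairwise disjoint cores such that the size of $\cC_j$ is at most $|A|+2^{O(j)}\beta^{O(1)}\sum_{a\in A^*}N_a$.
\end{lemma}

\begin{proof}
For an affine function $u$, let $\|u\|_a$ be its largest magnitude at a vertex of $T_a$. We claim that
\begin{equation}\label{eq:extrapolate}
 |u(z)|=O\bigl(\max\{1,S(a,z)/\gamma\}\bigr)\,\|u\|_a\qquad\text{for all }z\in Z .
\end{equation}
Let $\vartheta=4\gamma/\max\{S(a,z),4\gamma\}$ and $z'=(1-\vartheta)z_a+\vartheta z$. By~\eqref{eq:sigma} and convexity, $\sigma_a(z')\le40\gamma$. So $z_a$ and $z'$ both lie in $K_a$, where $|u|\le(D+1)\|u\|_a$. The claim follows from $u(z)=u(z_a)+(u(z')-u(z_a))/\vartheta$.

Scan the live sites in decreasing order of $N_a$. Add a site to $A^*$ if its core misses all cores chosen so far. Every live $a$ can then be assigned to some $a^*\in A^*$ such that $N_a\le N_{a^*}$ and the two cores share a point $z^\circ$.

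Let $u=\ell_a-\ell_{a^*}=S(a,\cdot)-S(a^*,\cdot)$. The function $u+40\gamma$ is nonnegative on $T_{a^*}$ and is at most $80\gamma$ at $z^\circ$. Every barycentric coordinate of $z^\circ$ is at least $1/(2D+2)$, so $\|u\|_{a^*}=O(\gamma)$. By symmetry, $\|u\|_a=O(\gamma)$. We may therefore divide the sites assigned to $a^*$ into $O(\beta)^{D+1}$ \emph{groups} so that
\[
 \|\ell_a-\ell_{a'}\|_{a^*}\le\gamma/(C\beta)
\]
for any $a,a'$ in one group. Here $C$ is a large constant.

We next show that each group meets few members of $\cC_j$. Let $1\le i\le j$, let $(A',Z')\in\cC_{i-1}$ contain two sites $a,a'$ of the group, and let $z$ be one of its pivots. Then $S(a,z)\le4\gamma_{i-1}$. Applying~\eqref{eq:extrapolate} to $a$ gives $|\ell_a(z)-\ell_{a^*}(z)|=O(\gamma_{i-1})$, and so $S(a^*,z)=O(\gamma_{i-1})$. Applying~\eqref{eq:extrapolate} to $a^*$ now gives
\[
 |\ell_a(z)-\ell_{a'}(z)|=O(\gamma_{i-1}/\gamma)\cdot\frac{\gamma}{C\beta}\le\frac{\gamma_i}{2^{D+1}},
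\]
provided $C$ is large enough. Thus the sites of the group in $A'$ have at most two rounded values at each pivot, and they meet at most $2^{D+1}$ classes. By induction, the group meets at most $2^{(D+1)j}$ members of $\cC_j$.

Each such member has at most $N_{a^*}$ points of $Z$. Summing over the groups proves the lemma.
\end{proof}

\subsection{From distances to affine functions}

We return to Lemma~\ref{lem:patch}. Shift the weights so that $\max_Ay=0$, which gives $L\le\psi_A\le(1+\theta)L$ on $Q$. For $\delta\ge\theta L$, the single pair $(\{a:y(a)\ge-2\delta\},X)$ is a $(\delta,3\delta)$-cover. It remains to treat $\delta<\theta L$. Sites with $y(a)<-2\theta L$ have slack greater than $\theta L$ everywhere, so we discard them.

\paragraph{The lifting.}
Let $\Omega=Q\times[0.95L,1.05L]$, a convex body of dimension $D=k+1$. For $z=(x,t)$, define
\[
 g_a(z)=t-f_a(x),\qquad G(z)=\max_a g_a(z)=t-\psi_A(x),\qquad \nu_a(z)=\frac{t+y(a)+\|x-a\|}{2L}.
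\]
The function $g_a$ is the height above the cone of $a$, and it is concave. On $\Omega$ we have $|\nu_a-1|\le1/20$. Moreover,
\[
 -\nu_ag_a=\frac{\|x-a\|^2-(t+y(a))^2}{2L}=\ell_a(z)+\frac{\|x\|^2-t^2}{2L}
\]
for an affine function $\ell_a$. Let $S$ be the slack of these affine functions, and put $P=\min_a(-\nu_ag_a)$. Then $S(a,\cdot)=-\nu_ag_a-P$.

For every $a$ we have $-\nu_ag_a\ge-\nu_aG$, with equality for a site attaining $G$. Using also $g_a=G-s_A$, we obtain, on $\Omega$,
\begin{equation}\label{eq:lift}
 |P+G|\le|G|/20,\qquad |S(a,z)-\nu_a\,s_A(a,x)|\le|G|/10 .
\end{equation}

\paragraph{The phases.}
We process the scales $\delta<\theta L$ in decreasing order. At the start of phase $\delta$, each $x\in X$ has an estimate $t(x)$ with $|t(x)-\psi_A(x)|\le10\delta$. Initially $t(x)=L$. The points $z_x=(x,t(x))$ lie in $\Omega$ and satisfy $|G(z_x)|\le10\delta$.

Run the procedure of Section~\ref{sec:affine} on $Z=\{z_x:x\in X\}$ with
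\[
 \beta=2^{\lceil\sqrt{\log_2(2+L/\eta)}\rceil},\qquad\gamma_J=3\delta .
\]
Here $J$ is the least integer for which $\gamma_0=3\delta\beta^J\ge L$, so $J=O(\sqrt{\log(2+L/\eta)})$.

By~\eqref{eq:lift}, $s_A(a,x)\le\delta$ implies $S(a,z_x)\le3\delta$, and $S(a,z_x)\le12\delta$ implies $s_A(a,x)\le14\delta$. So $\cC_J$ is the required cover. The procedure also gives $P(z_x)$ to within $3\delta$, and we add this approximation to $t(x)$. By~\eqref{eq:lift}, the new error is at most $\delta/2+3\delta\le5\delta$. This restores the invariant for phase $\delta/2$. The final estimates, with the shift undone, are the numbers $t_A(x)$.

\paragraph{Packing the cones.}
Fix a phase $\delta$ and a level with scale $\gamma\ge3\delta$. Take
\[
 \sigma_a=\max\{S(a,\cdot),\,-g_a\},
\]
which is convex. By~\eqref{eq:lift},
\[
 -g_a(z_x)=s_A(a,x)-G(z_x)\le\frac{S(a,z_x)+\delta}{0.95}+10\delta\le5\max\{S(a,z_x),\gamma\},
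\]
so~\eqref{eq:sigma} holds. The points of $Z$ lie close to a hypersurface, so we cannot count them by the volume of a cap. A weighted volume does count them.

\begin{lemma}\label{lem:cone}
Every live site $a$ satisfies
\[
 N_a\le\kappa+O(\Gamma)\int_{T_a^\circ}\frac{dz}{|G(z)|+\delta}.
\]
\end{lemma}

\begin{proof}
Let $\gamma'=\min\{\gamma,\theta L\}\ge\delta$. If $x$ is counted by $N_a$, then $s_A(a,x)\le5\gamma$ by~\eqref{eq:lift}. Consider the vertical segment
\[
 I_x=\{(x,f_a(x)+u):0\le u\le\gamma'\}\subset\Omega .
\]
On $I_x$ we have $g_a\ge0$ and $0\le G\le6\gamma$, so $S(a,\cdot)\le6\gamma$ by~\eqref{eq:lift}. Hence $I_x\subset K_a\subseteq E_a$.

Let $W$ be the set of all $x\in\Pi$ for which both endpoints of $I_x$ lie in the simplex $E_a$. This is the intersection of $\Pi$ with a conic range, so $N_a\le\kappa+\Gamma\vol_kW$.

Let $h=\max_{E_a}g_a$. Since $a$ is live, $W$ is nonempty, and so $h\ge\gamma'$. The set $E^+=E_a\cap\{g_a\ge0\}$ is convex. Shrink it by the factor $1-\gamma'/h$ toward a point where $g_a=h$. By concavity, $g_a\ge\gamma'$ on the shrunken copy. The segments $I_x$ for $x\in W$ lie in $E^+$ and avoid this copy, except possibly at their top endpoints. Therefore
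\[
 \gamma'\vol_kW\le\Bigl(1-(1-\gamma'/h)^D\Bigr)\vol E^+\le\frac{D\gamma'}{h}\vol E_a .
\]
It follows that $\vol_kW=O(\vol T_a^\circ/h)$.

It remains to show that $|G|+\delta=O(h)$ on $K_a$. There we have $G\ge g_a\ge-40\gamma$. At a point of $K_a$ with $G\ge0$, \eqref{eq:lift} gives
\[
 0.95\,G\le-P=S(a,\cdot)+\nu_ag_a\le40\gamma+1.05h .
\]
So $|G|=O(\gamma+h)$ on $K_a$. Also $|G|\le L$ on $\Omega$. Since $h\ge\min\{\gamma,\theta L\}\ge\delta$, the bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:patch}]
Only the running time remains to be bounded. Since $G(x,t)=t-\psi_A(x)$, integrating over $t$ first gives
\[
 \int_\Omega\frac{dz}{|G(z)|+\delta}\le2\ln(1+L/\delta)\vol_kQ .
\]
The cores in Lemma~\ref{lem:size} are disjoint subsets of $\Omega$. By Lemma~\ref{lem:cone}, every $\cC_j$ with $j\ge1$ therefore has size at most
\[
 2^{O(J)}\beta^{O(1)}\bigl(\kappa|A|+\Gamma\log(2+L/\eta)\vol_kQ\bigr).
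\]
The cover $\cC_0$ has size $|A|+|X|$. Apply Lemma~\ref{lem:affine} and sum over the $J$ levels and the $O(\log(2M/\eta))$ scales.
\end{proof}

\subsection{Random sets are regular}

The next lemma is a standard symmetrization bound. We include the proof because our points need not be identically distributed.

\begin{lemma}\label{lem:regular}
Let $X$ consist of at most $N$ independent random points of a flat $\Pi$, where $N\ge2$, and suppose their densities sum to at most $\Gamma_0$ everywhere. Then $X$ is $(O(\log N),8\Gamma_0)$-regular with probability at least $1-N^{-10}$.
\end{lemma}

\begin{proof}
Suppose a conic range $W$ has $|X\cap W|>C\log N+8\Gamma_0\vol(W\cap\Pi)$. Let $X'$ be an independent copy of $X$. By Markov's inequality, $|X'\cap W|\le|X\cap W|/4$ with probability at least $1/2$. So it suffices to bound the probability that some range has $|X\cap W|\ge C\log N$ and $|X'\cap W|\le|X\cap W|/4$.

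Condition on the unordered pairs of corresponding points of $X$ and $X'$. Membership of a point in $W$ is determined by the signs of $O(1)$ polynomials of bounded degree in the $O(1)$ parameters of $W$. Conic ranges therefore cut out only $N^{O(1)}$ subsets of $X\cup X'$~\cite{PR}. Fix such a subset, with $K\ge C\log N$ points. The difference $|X\cap W|-|X'\cap W|$ is a sum of at most $K$ independent uniform signs, and the event requires it to be at least $3K/5$. By Hoeffding's inequality, this has probability at most $e^{-9K/50}$. A union bound with $C$ large completes the proof.
\end{proof}

\section{A $(1+\eps)$-Approximate Algorithm}\label{sec:approx}

We now treat arbitrary inputs. We may assume that $\eps$ is below a suitable constant.

\subsection{Blocks and portals}\label{sec:blocks}

We use a quadtree form of the well-separated pair decomposition~\cite{CK}. Fix a small constant $\zeta=\zeta(d)\le\theta/2$, and start with two copies of a smallest axis-parallel cube containing $R\cup B$. Consider a pair $(Q,Q')$ of equal-sized cells for which $A=R\cap Q$ and $X=B\cap Q'$ are nonempty. If the diameter of the cells is at most $\zeta L$, where $L$ is the distance between them, declare $(A,X)$ a \emph{block}. Otherwise recurse on the pairs of children.

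The blocks partition $R\times B$. Each cell occurs in $O(1)$ pairs, and the depth is $O(\log(2\Phi))$. Hence $\sum(|A|+|X|)=O(n\log(2\Phi))$ over all blocks.

Let $q=\lceil\eps^{-1/2}\rceil$ and $m=q^{d-1}$. A block is \emph{small} if $\min\{|A|,|X|\}\le\sqrt m$, and \emph{large} otherwise. For a pair in a small block, let $c(r,b)=\|r-b\|$.

For a large block, let $o$ be the midpoint of the two cell centers. Let $\Pi$ be the hyperplane through $o$ that is orthogonal to a coordinate axis along which the centers differ most. Every segment from $Q$ to $Q'$ crosses $\Pi$ inside a $(d-1)$-cube $Q''$ of side $O(\zeta L)$ centered at $o$. Divide $Q''$ into $m$ equal subcubes and choose an independent uniform \emph{portal} in each. Call the set of portals $Y$. For small $\zeta$, both $(A,Q'',Y)$ and $(X,Q'',Y)$ are patches, with distance parameter between $L/3$ and $L$. For pairs in this block, define
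\[
 c(r,b)=\min_{x\in Y}\bigl(\|r-x\|+\|x-b\|\bigr).
\]
This cost is never evaluated explicitly.

The segment $rb$ crosses $\Pi$ within distance $O(\zeta L\sqrt\eps)$ of a portal. Apply the inequality
\begin{equation}\label{eq:taylor}
 \|v+w\|\le\|v\|+\frac{\langle v,w\rangle}{\|v\|}+\frac{\|w\|^2}{2\|v\|}
\end{equation}
to the two parts of the segment. The linear terms cancel. For small $\zeta$, and for every choice of portals, we get
\begin{equation}\label{eq:detour}
 \|r-b\|\le c(r,b)\le(1+\eps)\|r-b\|.
\end{equation}

\subsection{Construction of the graph}

Let $M$ be twice the diameter of $R\cup B$, and let $y$ be normalized and feasible for $c$. For each pair in a small block, add an arc of length $s(r,b)$. In a large block,
\[
 s(r,b)=\min_{x\in Y}\bigl(s_A(r,x)+[\psi_A(x)+\psi_X(x)]+s_X(b,x)\bigr),
\]
and the bracketed term is nonnegative because $y$ is feasible.

Apply Lemma~\ref{lem:patch} to both patches with accuracy $\eps L$. Reverse the arcs of the second graph. Join the two copies of each portal $x$ by an arc of length
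\[
 \max\{0,\ t_A(x)+t_X(x)-10\eps L\}.
\]
This underestimates the bracketed term by at most $20\eps L$. All auxiliary vertices are private to their block, so the union $H$ of these graphs satisfies
\[
 d_H(r,b)\le s(r,b)\le28\,d_H(r,b)+48\eps L\le28\bigl(d_H(r,b)+2\eps c(r,b)\bigr).
\]

\subsection{Cost and running time}

Apply Lemma~\ref{lem:iterate} with $\eta$ equal to $\eps$ times the smallest interpoint distance. Then $\eta\Lambda\le\eps\OPT$. By~\eqref{eq:detour}, the resulting map has cost at most $(1+O(\eps))\mu(\tau^*)$.

A small block contributes at most $(|A|+|X|)\sqrt m$ arcs. If a large block exists, then $m\le n^2$. By Lemma~\ref{lem:regular} with $N=n^2$, all portal sets are then $(O(\log n),\,8m/\vol Q'')$-regular, except with probability $O(n^{-18})$. The exceptional event is negligible in the expected time, because every portal set is $(m,0)$-regular. By Lemma~\ref{lem:patch}, a large block takes time
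\[
 (|A|+|X|+m)\,2^{O(\sqrt{\log(1/\eps)})}\polylog(n\Phi),
\]
and $m\le|A|\sqrt m$ for such a block. Summing over the blocks and rescaling $\eps$ gives our first theorem.

\begin{theorem}\label{thm:approx}
Let $\eps\in(0,1/2)$. For any instance in $\R^d$ with spread $\Phi$, a transportation map $\tau$ with $\mu(\tau)\le(1+\eps)\mu(\tau^*)$ can be computed in expected time
\[
 n\,\eps^{-(d-1)/4}\,2^{O(\sqrt{\log(1/\eps)})}\polylog(nU\Phi).
\]
\end{theorem}

\section{A High-Accuracy Algorithm}\label{sec:accurate}

When $B$ is itself regular, no portals are needed. Let $B\subset[0,1)^d$ be $(\kappa,\kappa n)$-regular, and let $R\subset[-\Delta,\Delta)^d$, where $\Delta\ge1$ is a power of two. Fix $\eta\in(0,1/2)$.

Form blocks as in Section~\ref{sec:blocks}, with root $[-\Delta,\Delta)^d$ and half-open cells, and let $M$ be the diameter of the root. In addition, stop at any pair of cells between which all distances are at most $\eta$, and call the resulting block \emph{near}. The depth is $O(\log(\Delta/\eta))$. Let $c(r,b)=0$ in near blocks and $c(r,b)=\|r-b\|$ elsewhere.

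Let $y$ be normalized and feasible for $c$. In a near block $(A,X)$, put $\bar y=\max_Ay$. Then
\[
 s(r,b)=(\bar y-y(r))+(-\bar y-y(b)),
\]
and both terms are nonnegative. One hub represents these slacks exactly.

Any other block $(A,X)$, with blue cell $Q'$, is a patch whose box is the closure of $Q'\cap[0,1)^d$. Here
\[
 s(r,b)=s_A(r,b)+[\psi_A(b)-y(b)],
\]
and the bracketed term is nonnegative. Build $H_A$ by Lemma~\ref{lem:patch}, using private copies of the blue points. Join the copy of $b$ to $b$ by an arc of length $\max\{0,t_A(b)-5\eta-y(b)\}$. The union $H$ over all blocks satisfies $d_H\le s$. Moreover, every path of length $l$ from $r$ to $b$ satisfies
\begin{equation}\label{eq:H}
 s(r,b)\le28\,l+24\eta .
\end{equation}

At each level of the quadtree, the blocks have $O(n)$ points in total and their boxes have total volume $O(1)$. So $H$ is built in $\kappa n\,2^{O(\sqrt{\log(\Delta/\eta)})}$ time. Lemma~\ref{lem:iterate}, with $\eta$ a small multiple of $\eps$, and Lemma~\ref{lem:regular} give the following.

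\begin{theorem}\label{thm:accurate}
Let $B\subset[0,1)^d$ be $(\kappa,\kappa n)$-regular. For every $R\subset[-\Delta,\Delta)^d$, all supplies, and every $\eps\in(0,1/2)$, a map $\tau$ with $\mu(\tau)\le\mu(\tau^*)+\eps\Lambda$ can be computed in expected time
\[
 \kappa n\,2^{O(\sqrt{\log(\Delta/\eps)})}\polylog(nU).
\]
A $\phi$-smooth set $B$ satisfies the hypothesis with $\kappa=O(\phi+\log n)$, with probability at least $1-n^{-10}$.
\end{theorem}

\section{An Exact Algorithm}\label{sec:exact}

\begin{theorem}\label{thm:exact}
Fix the supplies and demands, and fix a set $R$ whose coordinates have magnitude $n^{O(1)}$ and whose interpoint distances are at least $n^{-O(1)}$. There is an algorithm that always returns an optimal transportation map. If $B$ is $\phi$-smooth, its expected running time is
\[
 \phi\,n\,2^{O(\sqrt{\log n})}\polylog U .
\]
\end{theorem}

We may assume that $|R|\ge2$. We first show that near-ties are unlikely, and then use this to finish the algorithm of Section~\ref{sec:accurate} exactly.

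\subsection{Preliminaries: near-ties are rare}

Let $\rho=n^{-10}$. A point of the unit cube is \emph{clear} if its distance from every line through two red points is at least $\rho$. Since $d\ge2$, the points that are not clear have volume $O(n^2\rho)$. So all blue points are clear with probability $1-O(n^{-6})$.

Let $x$ be clear and let $r\ne r'$ be red. The angle $rxr'$ has sine at least $\rho\|r-r'\|/(\|x-r\|\|x-r'\|)$. Hence the unit vectors $(x-r)/\|x-r\|$ and $(x-r')/\|x-r'\|$ differ in some coordinate by at least $\xi$, for a number $\xi=n^{-O(1)}\le1$ that depends only on the bounds for $R$.

Let $\mathcal F$ be a finite family of functions of the form
\[
 F(x)=\text{const}+\sum_{r\in R}w(r)\|x-r\|,\qquad w\ge0,\quad\sum_rw(r)\le V,
\]
and let $F_*$ be their pointwise minimum. Call $x$ \emph{$\omega$-ambiguous} if two members of $\mathcal F$ are both within $\omega$ of $F_*$ at $x$, and their weight vectors differ by moving one unit from one red point to another.

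\begin{lemma}\label{lem:ties}
If $\omega\le\xi^2\rho/(64V)$, then the clear $\omega$-ambiguous points have volume $O(nV\omega/\xi^2)$.
\end{lemma}

\begin{proof}
Let $h=8\omega/\xi$. For a coordinate direction $e$, write $\partial^2F(x)=F(x+he)+F(x-he)-2F(x)$.

At a clear ambiguous point $x$, the derivatives of the two members differ by at least $\xi$ in some coordinate direction $e$. Bound $F_*(x+he)$ by the member with the smaller derivative, and $F_*(x-he)$ by the other. By~\eqref{eq:taylor},
\[
 \partial^2F_*(x)\le2\omega-h\xi+Vh^2/\rho\le-h\xi/2 .
\]

Now fix $e$ and a unit segment in that direction. For a $K$-Lipschitz function $F$, the integral of $\partial^2F$ over the segment telescopes and has magnitude at most $2Kh^2$. Comparing $F_*$ with a member that attains it at $x$ gives
\[
 \partial^2F_*(x)\le V\sum_r\partial^2\|\cdot-r\|(x),
\]
and each summand is nonnegative by convexity. So the positive part of $\partial^2F_*$ has integral at most $2Vnh^2$. Since $F_*$ is $V$-Lipschitz, the negative part has integral at most $2V(n+1)h^2$. The set where $\partial^2F_*\le-h\xi/2$ thus has length at most $4V(n+1)h/\xi$. Integrate over parallel segments and sum over the $d$ directions.
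\end{proof}

\begin{lemma}\label{lem:generic}
There are numbers $\eta_0=n^{-O(1)}<\rho$ and $\omega=(nU)^{-O(1)}$ such that the following hold with probability $1-O(n^{-4})$.
\begin{enumerate}
\item[(a)] All blue points are clear, and $B$ is $(\kappa,\kappa n)$-regular with $\kappa=O(\phi+\log n)$.
\item[(b)] For all red $r\ne r'$ and blue $b\ne b'$,
\[
 \bigl|\,\|r-b\|+\|r'-b'\|-\|r-b'\|-\|r'-b\|\,\bigr|>28\eta_0 .
\]
\item[(c)] No two maps of cost at most $\mu(\tau^*)+\omega$ differ by one unit along a simple alternating cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the bound above and Lemma~\ref{lem:regular}. Each blue point has density at most $\phi n\le n^2$.

For (b), condition on $b'$. Apply Lemma~\ref{lem:ties}, with $V=1$, to the two functions $\|x-r\|+\|r'-b'\|$ and $\|x-r'\|+\|r-b'\|$. Take a union bound over the at most $n^4$ quadruples.

For (c), fix a blue point $b$ and condition on the others. Let $\mathcal F$ contain the cost of each map as a function of the position of $b$, so that $V=U$. Two maps as in (c) whose cycle passes through $b$ make its position $\omega$-ambiguous. Apply Lemma~\ref{lem:ties} and take a union bound over $b$.
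\end{proof}

\subsection{Exact slack graphs}

The algorithm may \emph{give up} at the points indicated below. It then runs Orlin's algorithm~\cite{Orl} on the complete bipartite graph, in $O(n^3\log n)$ time.

Given $y$, build the graph of Section~\ref{sec:accurate} with $\eta=\eta_0$. Give up if there is a near block. This cannot happen under (a), and otherwise $c$ is the Euclidean cost.

Also give up if a hub of length $0$ has at least two red and two blue neighbors. The alternating sum in (b) equals the corresponding alternating sum of the slacks $s_A$, and in such a hub these lie in $[0,14\eta_0]$. So this cannot happen under (b).

Every hub of length $0$ is now a star, so it represents no more pairs than it has arcs. Delete these hubs, and replace each pair they represent by a \emph{direct arc} of length $s(r,b)$. We still have $d_H\le s$. Every other path has length at least $\eta_0$, so~\eqref{eq:H} gives $s\le52\,d_H$. The new graph is therefore a slack graph with no error. Since $s_A\le s$, every pair of slack at most $\eta_0$ has a direct arc.

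Apply Lemma~\ref{lem:iterate} with $\eps=0$ and a sufficiently small $\eta=(nU)^{-O(1)}$. We obtain $y$ and $\tau$ with
\[
 s(\tau)\le\min\{\eta_0,\ \omega/(n+1)\}.
\]
The graphs depend only on $\eta_0$, not on this smaller $\eta$. Under (a) and (b), the expected time is thus $\phi n\,2^{O(\sqrt{\log n})}\polylog U$.

\subsection{Certifying optimality}

Let $E$ be the set of pairs with slack at most $s(\tau)$. We can read it off the direct arcs. Maps are integral and $s(\tau^*)\le s(\tau)$, so $E$ contains the supports of $\tau$ and of every optimal map.

Form a directed graph with an arc $r\to b$ for each $(r,b)\in E$, and an arc $b\to r$ whenever $\tau(r,b)>0$. Test whether it has a simple cycle with more than two arcs. There is no such cycle exactly when the pairs of $E$ inside each strongly connected component form a tree, so the test takes linear time. Return $\tau$ if there is no such cycle, and give up otherwise.

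\begin{proof}[Proof of Theorem~\ref{thm:exact}]
If an optimal map $\tau^*$ differs from $\tau$, then $\tau^*-\tau$ decomposes into simple cycles of this directed graph, each with at least four arcs. So a returned $\tau$ is optimal, and the algorithm is always correct.

Suppose the test finds a cycle. Sending one unit around it gives a map $\tau'$ with $s(\tau')\le(n+1)s(\tau)\le\omega$. Both $\tau$ and $\tau'$ then have cost at most $\val(y)+\omega\le\mu(\tau^*)+\omega$, which violates (c). Hence the algorithm does not give up when (a), (b), and (c) hold, and its expected time is then as claimed.

These conditions fail with probability $O(n^{-4})$. In that case $B$ is still $(n,0)$-regular, so the expected time, including Orlin's algorithm, is $O(n^3\polylog(nU))$. The contribution to the overall expectation is negligible.
\end{proof}

\end{document}
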